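\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\dP}{\mathbb P}
\newcommand{\dE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\se}{\mathsf e}
\newcommand{\sH}{\mathsf H}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\EL}{EL}

\title[No LDP for the sum of a diagonal and a Wigner matrix]
{Failure of the large deviation principle for the spectrum of the sum of a diagonal matrix and a Wigner matrix}
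\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the sum $D_N+W_N$ of a deterministic diagonal matrix and a Wigner matrix. When the entries of $W_N$ are Gaussian, its empirical spectral measure satisfies a large deviation principle in the scale $N^2$. We show that this does not extend to bounded entries. For every non-degenerate entry law with finite support, such as the Rademacher law, there is a periodic diagonal for which no large deviation principle holds in this scale, whatever the rate function. The phenomenon survives small perturbations, and so it also occurs for some laws with a smooth density.
\end{abstract}

\maketitle

\section{Introduction}

The sum of a deterministic diagonal matrix $D_N$ and a Wigner matrix $W_N$ is one of the oldest models of random matrix theory. Pastur \cite{Pa} proved that its empirical spectral measure converges, and the limit is the free convolution of the limiting spectral measure of $D_N$ with a semicircle law. When the entries are bounded, macroscopic deviations from this limit have probability at most $e^{-cN^2}$, by the concentration method of Guionnet and Zeitouni \cite{GZ00}. This paper asks whether these probabilities have an exponential rate.

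For Gaussian entries they do. The large deviation principle is due to Ben Arous and Guionnet \cite{BAG} when $D_N=0$, and to Guionnet and Zeitouni \cite{GZ02} in general. For the sum of two unitarily invariant matrices, see \cite{BGH,NS}. Bordenave and Caputo \cite{BC} treated entries with tails heavier than Gaussian, where the scale is smaller. For the largest eigenvalue, the method of tilting by spherical integrals, introduced by Guionnet and Ma\"ida \cite{GM} and Guionnet and Husson \cite{GH}, has given large deviation results in the scale $N$ well beyond the Gaussian case \cite{CDG}, including for $D_N+W_N$ \cite{McK}. The corresponding question for the empirical measure of matrices with sub-Gaussian entries is singled out as open in \cite{GM}. A recent conjecture in this direction can be found in \cite{Formal}.

We show that for $D_N+W_N$ the answer is negative. For every non-degenerate finitely supported entry law, there is a diagonal of some period $\ell$, and a fixed event for the spectral measure, which is exponentially less likely in dimensions $N=3\ell\,2^m$ than in infinitely many dimensions $N=\ell\,2^m$. The spectral measure of $D_N$ is exactly the same in all these dimensions. The result covers Rademacher matrices and adjacency matrices of dense Erd\H os--R\'enyi graphs. We do not settle the case $D_N=0$, and the proof gives no explicit bound on $\ell$.

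The mechanism is arithmetic. We choose the event so that its most likely realizations contain many repeated rows, and the pattern of repetitions defines permutations. The spectrum then forces these permutations to form an approximate action of a group with Kazhdan's property (T), and forces one block of the matrix to behave like a Walsh--Hadamard matrix. This is possible only if the size of the block is close to a power of two.

The idea that approximate actions of Kazhdan groups contain exact finite structures comes from Kun \cite{Kun} and Kun and Thom \cite{KT}. It also underlies \cite{AT1} and the construction of a non-sofic group \cite{OAI}. Closest in spirit to our result is the non-convergence of the first order theories of matrix algebras, proved by Alekseev and Thom \cite{AT2} and by Ando and Goldbring \cite{AG}. Their sentences use alternating quantifiers, whereas we can only observe the spectrum of one matrix. We also use versions of linearity testing \cite{BLR}, of the theorem of Friedgut, Kalai and Naor \cite{FKN}, and of linearization \cite{HT}.

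\section{Statement of the results}\label{sec:results}

Let $(x_{ij})_{i\le j}$ be independent with law $\nu$, and set $x_{ji}=x_{ij}$. Given a real sequence $(d_i)$, let
\[
D_N=\diag(d_1,\dots,d_N),\qquad W_N=N^{-1/2}(x_{ij})_{i,j\le N},\qquad H_N=D_N+W_N,
\]
and let $\hat\mu_N$ be the empirical spectral measure of $H_N$.

\begin{assumption}\label{hyp}
The law $\nu$ has finite support and is not a Dirac mass.
\end{assumption}

Translating $\nu$ changes $W_N$ by a matrix of rank one, and dilating $\nu$ can be compensated by dilating $D_N$. We therefore suppose in the proofs that the extreme points of the support of $\nu$ are $-1$ and $1$.

Most of our matrices are made of $n\times n$ blocks, and we normalize by $n$ whatever their size:
\[
\tau(A)=\frac1n\Tr A,\qquad \|A\|_2^2=\tau(A^TA),\qquad \mu_A=\frac1n\sum_i\delta_{\lambda_i(A)}.
\]
The operator norm is $\|A\|$, and $\dd$ is the L\'evy distance between measures of equal mass. A \emph{sign matrix} has entries $\pm n^{-1/2}$. A \emph{matching} is a symmetric signed permutation matrix with zero diagonal.

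We write $A\approx B$ if $A-B$ is the sum of a matrix of norm $o(1)$ and a matrix of rank $o(n)$. This holds if $\|A-B\|_2\to0$. It is preserved under multiplication by matrices bounded in $\|\cdot\|$ or in $\|\cdot\|_2$. For symmetric matrices it implies $\dd(\mu_A,\mu_B)\to0$.

Our first result is deterministic. It exhibits a spectral problem whose approximate solvability depends on the dimension.

\begin{proposition}\label{prop:det}
There exist an even integer $k$, a diagonal $k\times k$ matrix $D_0$, distinct numbers $\kappa_1,\dots,\kappa_J>0$, a compactly supported measure $\mu_0$ and $\eps_0>0$ with the following properties. Consider the $kn\times kn$ matrices
\[
H=D_0\otimes I_n+W+\sum_{j=1}^J\kappa_jM_j,
\]
where $W$ is symmetric with entries in $[-n^{-1/2},n^{-1/2}]$ and the $M_j$ are matchings.
\begin{enumerate}
\item[(i)] Along a sequence of powers of two $n$, there are such matrices with $\mu_H\to\mu_0$, in which $W$ is a sign matrix of bounded norm.
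\item[(ii)] If $n=3\cdot2^m$ and $m$ is large, every such matrix satisfies $\dd(\mu_H,\mu_0)>\eps_0$.
\end{enumerate}
\end{proposition}

Fix these data. For an integer $K$, set $N=(k+JK)n$, $\Delta_j=K/\kappa_j$ and
\[
D=\Big(D_0\otimes I_n+\sum_j\kappa_jI_{kn}\Big)\oplus\Delta_1I_{Kn}\oplus\dots\oplus\Delta_JI_{Kn},\qquad W=n^{-1/2}(x_{ij})_{i,j\le N}.
\]
With $\nu_*$ the largest mass of an atom of $\nu$, let
\[
\alpha_K=\frac{J^2K^2}2\log\nu_*+\frac{JkK}2\log\big(2\,\nu(\{1\})\,\nu(\{-1\})\big).
\]
In the next two bounds, the constants $c_0,c_1>0$ do not depend on $K$.

\begin{proposition}\label{prop:down}
Under Assumption \ref{hyp}, for $K$ large there is a compactly supported measure $\mu_K$ such that, for every $\eps>0$,
\[
\limsup_{n=2^m\to\infty}\frac1{n^2}\log\dP\big(\dd(\mu_{D+W},\mu_K)\le\eps\big)\ge\alpha_K-c_0.
\]
\end{proposition}

\begin{proposition}\label{prop:up}
Under Assumption \ref{hyp}, for $K$ large and for the same $\mu_K$, there is $\delta>0$ such that
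\[
\limsup_{n=3\cdot2^m\to\infty}\frac1{n^2}\log\dP\big(\dd(\mu_{D+W},\mu_K)\le\delta\big)\le\alpha_K-c_1K^{99/100}.
\]
\end{proposition}

Together they give our main result.

\begin{theorem}\label{theo:main}
Under Assumption \ref{hyp}, there exist a periodic sequence $(d_i)$, a compactly supported probability measure $\mu$ and $\delta>0$ such that
\begin{equation}\label{eq:main}
\liminf_{N\to\infty}\frac1{N^2}\log\dP\big(\dd(\hat\mu_N,\mu)\le\delta\big)
<\inf_{\eps>0}\limsup_{N\to\infty}\frac1{N^2}\log\dP\big(\dd(\hat\mu_N,\mu)\le\eps\big).
\end{equation}
In particular, the law of $\hat\mu_N$ satisfies no large deviation principle in the scale $N^2$ for the weak topology.
\end{theorem}

\begin{corollary}\label{cor:stable}
For $H_N$ as in Theorem \ref{theo:main}, there is $\eta>0$ with the following property. If $H'_N$ are random symmetric matrices such that
\[
\limsup_{N\to\infty}\frac1{N^2}\log\dP\Big(\frac1N\Tr(H_N'-H_N)^2>\eta\Big)\le-\frac1\eta,
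\]
then their empirical spectral measures satisfy no large deviation principle in the scale $N^2$.
\end{corollary}

Thus one may convolve $\nu$ with a smooth density of small support, add a small multiple of an independent GOE matrix, or move the $d_i$ slightly so that their limiting distribution has a density.

Section \ref{sec:walsh} establishes a rigidity property of the Walsh matrix, from which Proposition \ref{prop:det} is deduced in Section \ref{sec:det}. The lower and upper bounds are proved in Sections \ref{sec:down} and \ref{sec:up}, and Section \ref{sec:end} concludes. Three auxiliary lemmas are collected in the Appendix.

\section{Rigidity of the Walsh matrix}\label{sec:walsh}

Let $R$ be the free unital $\F$-algebra on $s,\bar s,t,\bar t,p$. Let $*$ be the anti-involution that exchanges $s$ with $\bar s$, exchanges $t$ with $\bar t$, and fixes $p$. Let $\mathcal I$ be the ideal generated by $s\bar s-1$, $t\bar t-1$ and $st-t^2s$, and put
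\[
q=1+p+tp\bar t.
\]
The next lemma rests on the classical parity argument for the Baumslag--Solitar relation.

\begin{lemma}\label{lem:q}
If $T$ is a nonzero finite $R/\mathcal I$-module, then $qT\ne0$.
\end{lemma}

\begin{proof}
On $T$, the map $t$ is invertible and conjugate to $t^2$, so its order $l$ is odd. Hence $\sum_{i=0}^{l-1}t^iqt^{-i}=l=1$.
\end{proof}

For $m$ odd, $V=\F^{\mathbb Z/m}$ is such a module, with $t\delta_j=\delta_{j+1}$, $s\delta_j=\delta_{2j}$ and $p\delta_j=j\delta_j$ for $0\le j<m$. On $V$, the map $*$ is transposition for the standard bilinear form, and $q$ is the coordinate projection onto $\delta_0$.

Let $G=\EL_6(R)$ be the group generated by the matrices $e_{ij}(r)=1+rE_{ij}$, $i\ne j$. Write $\bar\imath=i+3 \bmod 6$, and for $\lambda\in M_6(R)$ set $(\lambda^\dagger)_{ij}=(\lambda_{\bar\jmath\,\bar\imath})^*$. This anti-involution preserves $G$. Let $\Gamma\cong\EL_3(R)$ be generated by the $e_{ij}(r)e_{\bar\jmath\,\bar\imath}(r^*)$ with $i,j\le3$. Choose $\gamma_1,\gamma_2\in\mathrm{GL}_3(\F)$ with $1+\gamma_1+\gamma_2=0$, for instance in $\mathbb F_8^\times$, and regard them as elements of $G$ acting on the first three coordinates.

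An \emph{approximate Walsh system} consists of a sequence of sets $X$, of sizes $n\to\infty$, and of the following objects on each of them:
\begin{itemize}
\item signed permutation matrices $U_g$, $g\in G$, written $U_g\delta_x=\pm\delta_{gx}$;
\item functions $f_\lambda:X^2\to\F$, $\lambda\in M_6(R)$, and $u,Q:X\to\F$;
\item a sign matrix $F$.
\end{itemize}
They must satisfy the conditions below, where $\circ$ is the entrywise product. Each identity is required for fixed $g,h,\gamma,\lambda,\lambda'$, either up to $o(1)$ in $\|\cdot\|_2$ or outside a proportion $o(1)$ of the arguments.
\begin{enumerate}
\item[(W1)] $U_gU_h=U_{gh}$.
\item[(W2)] $f_{\lambda+\lambda'}=f_\lambda+f_{\lambda'}$ and $f_\lambda(gx,hy)=f_{h^\dagger\lambda g}(x,y)$, and $f_\lambda=0$ for $\lambda\in M_6(\mathcal I)$.
\item[(W3)] $f_{qE_{41}}(x,y)=u(x)u(y)$. For $x$ uniform, the bits $u(e_{12}(t^i)x)$, $i\ge1$, are asymptotically independent and uniform.
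\item[(W4)] $U_g^TF=F\circ(-1)^{f_{1+g}}=FU_{g^\dagger}$.
\item[(W5)] $Q(\gamma x)=Q(x)$ for $\gamma\in\Gamma$, and $Q(x)+Q(\gamma_1x)+Q(\gamma_2x)=0$.
\item[(W6)] There is a symmetric orthogonal $F'$ with $\|F-F'\|_2\to0$ and $F'SF'=SF'S$, where $S=\diag((-1)^Q)$.
\end{enumerate}

The \emph{standard system} has $X=V^6$, with $U_g$ the permutation matrices of the linear action. With $\beta(x,y)=\sum_i\langle x_i,y_{\bar\imath}\rangle$, it is given by
\[
f_\lambda(x,y)=\beta(\lambda x,y),\quad u(x)=\langle x_1,\delta_0\rangle,\quad Q(x)=\sum_{i\le3}\langle x_i,x_{\bar\imath}\rangle,\quad F=n^{-1/2}(-1)^\beta.
\]
Here the first $m$ bits in (W3) are independent, and all the identities hold exactly. For (W6), use $Q(x+y)=Q(x)+Q(y)+\beta(x,y)$ and $\sum_x(-1)^{Q(x)}=\sqrt n$.

\begin{proposition}\label{prop:rigid}
For every approximate Walsh system, the distance from $\log_2n$ to $\mathbb Z$ tends to zero.
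\end{proposition}

We use two known theorems. The first, due to Ershov and Jaikin-Zapirain \cite{EJ}, says that $\EL_d(R)$ has property (T) for $d\ge3$. Thus, in any unitary representation, the distance from a vector to the invariant vectors is at most a constant times its displacement under a fixed finite generating set. The subgroup
\[
G_1=\langle e_{ij}(r):j\ne1\rangle\cong\EL_5(R)\ltimes R^5
\]
also has property (T), because every element of $R^5$ is a sum of at most ten conjugates of one basis vector under $\EL_5(R)$.

The second is Kun's decomposition theorem \cite{Kun}, in the form recalled in \cite[Section 2]{AT1}. Consider a group with property (T), a finite generating set, and a sofic approximation, that is, a sequence of asymptotically multiplicative and asymptotically free actions on finite sets. After changing the generators on a proportion $o(1)$ of the points, every connected component of the Schreier graph is a point or has Cheeger constant bounded below by a fixed positive number.

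The action on $X$ need not be free. However, $R$ is residually finite, hence so is $G$. The product $\tilde X$ of $X$ with suitable finite quotients of $G$ is therefore a sofic approximation. We apply Kun's theorem to $G$ and to $G_1$ on $\tilde X$, and we pull back all functions from $X$ to $\tilde X$.

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
It suffices to argue along an arbitrary non-principal ultrafilter. We pass to ultraproducts, equipped with their Loeb measures. An object is \emph{internal} if it is given by a sequence of objects at finite level, and an internal sequence of finite sets is \emph{hyperfinite}. We write $\simeq$ for equality up to an infinitesimal.

Call a component \emph{good} if the countably many almost everywhere statements under consideration also hold almost everywhere relative to it. By Fubini's theorem, almost every point lies in a good component. Applying the Cheeger inequality to the level sets of each coordinate gives the following principle.
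\begin{enumerate}
\item[(P)] Let $\phi$ be a bounded internal map from a good component to an $\ell^1$ space. If $\phi(gx)\simeq\phi(x)$ almost everywhere for each generator $g$, then $\phi$ is almost everywhere infinitesimally close to a constant.
\end{enumerate}
In particular, the action on a good component is ergodic.

\smallskip\noindent\emph{Step 1: the rows belong to a discrete module.}
Let $Y$ be a good $G$-component $Y_1$, or the disjoint union of $Y_1$ and another good $G$-component, with equal weights. Let $\cV$ be the set of additive maps $w:R^6\to L^0(Y,\F)$ such that $w(\xi)(hy)=w(h^\dagger\xi)(y)$ for $h\in G$. It is a left $R$-module under $(rw)(\xi)=w(\xi r)$.

Let $\se_i$ be the basis of $R^6$. We claim that if $w$ is nonzero on a component of $Y$, then each $w(\se_i)$ has support of relative measure at least $1/24$ there. Indeed, this measure $\theta$ is the same for all vectors in the $G$-orbit of $\se_1$. Since $r\se_i=(r\se_i+\se_j)+\se_j$, every $w(\xi)$ has support of measure at most $12\theta$. Averaging $\xi$ over finite subgroups of $R^6$ shows that the union of these supports has measure at most $24\theta$. The union is invariant and not null, so it has measure one.

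By countable saturation, there is an internal set $X_0$ of full measure such that, for $x\in X_0$, the formula
\[
a_j(x)(\xi)=f_{\xi\se_j^T}(x,\cdot),\qquad 1\le j\le6,
\]
defines elements of $\cV$ annihilated by $\mathcal I$. By (W2), the vector $a=(a_j)\in\cV^6$ satisfies $a(gx)=ga(x)$ almost everywhere.

The claim makes the vanishing of a finite sum $\sum_ir_ia_{j_i}(x^i)$ an internal condition on the points $x^i\in X_0$. It means that $\sum_if_{r_iE_{1j_i}}(x^i,\cdot)$ has density less than $1/100$ on each component of $Y$. The values of such an expression on an internal set therefore form a hyperfinite set. Addition, and multiplication by a given $r\in R$, are internal maps between sets of this kind. All subgroups of $\cV$ and all measures on $\cV$ considered below live on such sets.

By (W3), $(qa_1(x))(\se_4)=u(x)u(\cdot)$. By the claim, $qa_1(x)$ takes almost everywhere at most one nonzero value $v$. Also by (W3), $u$ is nonzero somewhere on almost every orbit. So $v$ exists and is nonzero on $Y_1$, and $a(x)\ne0$ almost everywhere. Applying $e_{1j}(r)$, we obtain
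\begin{equation}\label{eq:v}
qra_j(x)\in\{0,v\}\quad\text{almost everywhere, for $r\in R$ and $j\ge2$.}
\end{equation}

\smallskip\noindent\emph{Step 2: a hyperfinite submodule.}
Let $x$ be uniform in a good $G_1$-component. Put $z=(a_2,\dots,a_6)$, and let $m_z$ be the conditional law of $a_1$ given $z$. The law of $a$ is $G_1$-invariant up to an infinitesimal in total variation. Each element of $G_1$ permutes the values of $z$ and translates $a_1$ by a function of $z$. Hence (P) applies to the map $x\mapsto m_{z(x)}-a_1(x)$. It gives a probability measure $\rho$ such that
\begin{equation}\label{eq:rho}
m_{z(x)}\simeq a_1(x)+\rho\quad\text{almost everywhere.}
\end{equation}

Take two points that are conditionally independent given $z$. The sum $w$ of their first coordinates has law $\simeq\rho$, and \eqref{eq:rho} gives $w+\rho\simeq\rho$. So for some infinitesimal $\theta$, the set $T_0=\{w:\|(w+\rho)-\rho\|_{\rm TV}\le\theta\}$ has $\rho$-measure at least $1-\theta$. Let
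\[
T=\{w:\|(w+\rho)-\rho\|_{\rm TV}<1/2\}.
\]
If $w\in T$, then $w+T_0$ meets $T_0$, so $w$ moves $\rho$ by at most $2\theta$. Thus $T$ is a hyperfinite subgroup. Averaging over $T$ shows that $\rho$ is infinitesimally close to the uniform law on $T$.

Invariance under $e_{1j}(r)$ shows that $ra_j(x)\in T$ almost everywhere, for all $r\in R$ and $j\ge2$. No proper hyperfinite subgroup $T'$ of $T$ has this property. Indeed, the coset $a_1(x)+T'$ would be almost everywhere constant by (P), which contradicts \eqref{eq:rho}. Taking $T'=\{w\in T:rw\in T\}$ shows that $T$ is an $R/\mathcal I$-module. Taking $T'=\{w\in T:qw\in\{0,v\}\}$ and using \eqref{eq:v} shows that $qT\subset\{0,v\}$.

Lemma \ref{lem:q} transfers to hyperfinite modules. Hence every nonzero hyperfinite submodule of $T$ contains $v$. The quotient by such a submodule is annihilated by $q$, and so is zero. Thus $T$ is zero or internally simple. The nonzero modules $T$ attached to different $G_1$-components all contain $v$, so they coincide. We keep the letter $T$ for this common module. Permuting coordinates, we get $a(x)\in T^6$ almost everywhere.

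At finite level, $T$ is a simple module on which $q$ has rank one. Its endomorphism field is therefore $\F$, and $R\to\operatorname{End}_{\F}(T)$ is onto by the density theorem. So $G$ acts \emph{exactly} on $T^6$, through the whole group $\mathrm{SL}(T^6)$. The independent bits in (W3) are functions of $a(x)$, so $|T|$ is infinitely large.

\smallskip\noindent\emph{Step 3: the rows of $f_1$ are functions of $a$.}
For $Y=Y_1\sqcup Y_2$, restriction to $Y_1$ is injective on the module just constructed, because its kernel is a hyperfinite submodule not containing $v$. From now on $a$ and $T$ refer to $Y=Y_1$. Since $f_1(x,\cdot)=\sum_ja_j(x)(\se_j)$, injectivity shows that $a(x)$ determines $f_1(x,\cdot)$ on each good $Y_2$, for almost every $x$. Let $\Psi(b,y)$ be the majority value of $f_1(x,y)$ on $\{x:a(x)=b\}$. Averaging over $Y_2$ gives
\begin{equation}\label{eq:Psi}
f_1(x,y)=\Psi(a(x),y)\quad\text{almost everywhere on }X^2.
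\end{equation}

\smallskip\noindent\emph{Step 4: $X$ is a union of copies of $T^6$.}
Let $\Omega=\sqrt n\,F\circ(-1)^{f_1}$. By (W2) and (W4), $U_g^T\Omega=\Omega$ almost everywhere. Conjugate $F$ and the $U_g$ by the diagonal matrix formed from a typical column of $\Omega$. This preserves (W1)--(W6) and removes the signs of the $U_g$ almost everywhere. We now have $\Omega(gx,y)=\Omega(x,y)$ almost everywhere.

Give $X$ the normalized Hamming distance between rows of $\Omega$. By (W6), on an internal set of full measure, distinct rows of $F$ differ in at least a third of their entries. Together with \eqref{eq:Psi}, this gives an internal set $X_1$ of full measure such that $a$ maps every ball of radius $1/8$ in $X_1$ injectively into $T^6$.

On a good $G$-component, the rows of $\Omega$ are almost constant by (P). The law of $a$ on this component is infinitesimally close to uniform. To see this, apply property (T) to the square root of the law in $\ell^2(T^6)$, and recall that $a\ne0$ almost everywhere. So for $x$ in an internal set $X_2\subset X_1$ of full measure, the ball of radius $1/100$ about $x$ contains $(1-o(1))|T|^6$ points of $X_1$.

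Take a maximal family in $X_2$ with mutual distances greater than $1/8$, and let $l$ be its size. The large balls about these points cover $X_2$, and the small balls are disjoint. Comparing their sizes, we see that the small balls cover almost all of $X$. The points $x$ and $gx$ are almost everywhere at infinitesimal distance. Up to null sets we have thus identified
\[
X=T^6\times\{1,\dots,l\},\qquad g(b,c)=(gb,c).
\]

\smallskip\noindent\emph{Step 5: $l=1$.}
Work in the tracial ultraproduct of the matrix algebras, where $F=F'$. The action of $\mathrm{SL}(T^6)$ on nonzero vectors is doubly transitive. So its permutation representation on $T^6$ is irreducible apart from two trivial summands. Property (T), applied to the exact action by conjugation, shows that the commutant $\mathcal C$ of the $U_g$ is the ultraproduct of the algebras $I\otimes M_l$. By (W4), $F\mathcal CF=\mathcal C$.

For $\Theta\in\mathcal C$, (W6) gives
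\[
\tau(S\Theta)=\tau(SFS\cdot F\Theta F)=0.
\]
The last equality follows from the Cauchy--Schwarz inequality, since $SFS$ is a sign matrix while $F\Theta F$ has a representative supported on a proportion $|T|^{-6}$ of the entries. Hence the restriction $S_c$ of $(-1)^Q$ to $T^6\times\{c\}$ has infinitesimal mean for almost every $c$.

The group $\Gamma$ acts doubly transitively on the nonzero vectors of each factor of $T^3\times T^3$. Taking the scalar product of the two permutation characters, we see that it has at most two orbits on pairs of nonzero vectors. By (W5) and property (T), $S_c$ is almost constant on each of these orbits, for almost every $c$. So there are two orbits, and $S_c=\pm S_0$, where $S_0$ equals $1$ on one orbit and $-1$ on the other. The three-term identity in (W5) can hold for only one of the two signs. Thus $S_c$ does not depend on $c$, and $S$ commutes with $\mathcal C$.

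It follows that $FSF$ commutes with $\mathcal C$, and so does $F=S(FSF)S$. If $l\ge2$, then $\mathcal C$ contains a diagonal projection $\Theta$ with trace in $[1/3,2/3]$. As $F$ is a sign matrix, $\|\Theta F(1-\Theta)\|_2^2\ge2/9$, a contradiction. So $l=1$ and $n/|T|^6\simeq1$, where $|T|$ is a power of two.
\end{proof}

\section{A spectral problem that depends on the dimension}\label{sec:det}

We now prove Proposition \ref{prop:det}. We express (W1)--(W6) first through traces, then through the spectra of finitely many compressions of one matrix, and finally through one spectrum. Fix a finite list $\mathcal L$ of instances of (W1)--(W6).

\begin{lemma}\label{lem:words}
There exist an even integer $r$ and, along a sequence of powers of two $n$, symmetric sign matrices $Z^*$ of bounded norm and matchings $M^*$, of size $rn$, such that the trace of every word in their blocks converges. Moreover, there is a finite set $\mathcal W$ of words of length at least two in the off-diagonal blocks, with the following property.

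Along any sequence of dimensions, let $Z$ be symmetric sign matrices, $\tilde Z$ symmetric matrices of bounded norm with $\|Z-\tilde Z\|_2\to0$, and $M$ matchings. If the words of $\mathcal W$ have the same limiting traces for $(\tilde Z,M)$ as for $(Z^*,M^*)$, then $\mathcal L$ can be satisfied along this sequence.
\end{lemma}

\begin{proof}
We rewrite $\mathcal L$ in terms of sign matrices and signed permutations, using two observations.

First, the product of four signs $b_1,\dots,b_4$ is $1$ if and only if $(b_1+b_2+b_3-b_4)/2$ is a sign. So the statement that the entrywise product of four sign matrices is positive is a linear relation involving a fifth sign matrix.

Second, let $S,P,P'$ be signed permutations such that
\[
S^2=1,\qquad P^2=-1,\qquad SP=PS,\qquad 2P'=1+S+P-SP.
\]
Then $S$ is diagonal. Indeed $P$ and $SP$ fix no point, so if $S$ moved $x$, column $x$ of the right-hand side would have four nonzero entries. Likewise, if the relations hold up to $o(1)$, then $S$ is diagonal outside $o(n)$ points. Conversely, such $P$ and $P'$ exist when $S$ is diagonal and both its eigenspaces have even dimension. This handles $S$ and $S_u=\diag((-1)^u)$.

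In the standard system, take a uniformly random sign matrix $\Xi_0$ and put $\Xi_\lambda=\Xi_0\circ(-1)^{f_\lambda}$. We can fix a realization for which the finitely many $\Xi_\lambda$ that we need have norm at most $3$. In general, we define $f_\lambda$ from sign matrices $\Xi_\lambda$ by this same formula. Then (W2) says that $\Xi_\lambda=\Xi_0$ for $\lambda\in M_6(\mathcal I)$, and that the products
\[
\Xi_0\circ\Xi_\lambda\circ\Xi_{\lambda'}\circ\Xi_{\lambda+\lambda'},\qquad
(U_g^T\Xi_\lambda U_h)\circ(U_g^T\Xi_0U_h)\circ\Xi_{h^\dagger\lambda g}\circ\Xi_0
\]
are positive. The first equality in (W4) says the same of $(U_g^TF)\circ F\circ\Xi_{1+g}\circ\Xi_0$. The identity in (W3) reads
\[
2\,\Xi_{qE_{41}}=\Xi_0+S_u\Xi_0+\Xi_0S_u-S_u\Xi_0S_u,
\]
and the independence in (W3) prescribes traces of products of conjugates of $S_u$. The remaining conditions, including $F=F^T$ and $F^2=1$, are already polynomial.

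Place all these sign matrices in distinct off-diagonal blocks of $Z^*$, and fill the remaining blocks with $F$. Place the signed permutations in off-diagonal blocks of $M^*$, on disjoint pairs of indices, and add the relations saying that these blocks are orthogonal. Pass to a subsequence on which all traces converge. Let $\mathcal W$ consist of the words occurring in the prescribed traces and in the squared $\|\cdot\|_2$ norms of the relations. Words of length one are lengthened by a factor $U_1U_1^T$.

Under the hypothesis, the relevant blocks of $M$ agree with signed permutations outside $o(n)$ columns, and all the relations hold up to $o(1)$ for $(\tilde Z,M)$. Those which are linear in the sign matrices pass to $Z$. The others give (W6) by functional calculus.
\end{proof}

For an orthogonal projection $p$ of $\R^k$ and a $kn\times kn$ matrix $V$, let $V[p]$ be the compression of $V$ to the range of $p\otimes I_n$.

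\begin{lemma}\label{lem:windows}
There exist an even $k$, orthogonal projections $p_i$ of $\R^k$ with sum $I_k$, one of which has rank one, and, along the sequence of Lemma \ref{lem:words}, symmetric sign matrices $W^*$ of bounded norm and matchings $M_0^*$, of size $kn$, with the following property.

Along any sequence of dimensions, let $W$ be symmetric with entries bounded by $n^{-1/2}$, and let $M_0$ be matchings. If each $(W+M_0)[p_i]$ has the same limiting spectral measure as $(W^*+M_0^*)[p_i]$, then $\mathcal L$ can be satisfied along this sequence.
\end{lemma}

\begin{proof}
Let $\sH$ be the symmetric Sylvester--Hadamard matrix of a large order $h$. Its entries are $\pm1$, its trace is zero, and its eigenvalues are $\pm\sqrt h$. Choose a generic orthonormal eigenbasis $v_1,\dots,v_h$. The only matrices with entries in $\{0,\pm1\}$ that are diagonal in this basis then lie in the span of $I_h$ and $\sH$. Among them, those with all entries $\pm1$ are $\pm\sH$, and the partial signed permutations are $0$ and $\pm I_h$.

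Let $\mathbf 1$ be the $2\times2$ matrix of ones, $b=(2,1)/\sqrt5$ and $b'=(-1,2)/\sqrt5$. Take
\[
\R^k=\R^r\otimes\R^h\otimes\R^2,\qquad W^*=Z^*\otimes\sH\otimes\mathbf 1,\qquad M_0^*=M^*\otimes I_{2h}.
\]
For $i\le h$, let $p_i$ project onto $\R^r\otimes v_i\otimes b$. We first show that these projections force the tensor form.

For a $2h\times2h$ matrix $A$, put $A'=(I_h\otimes b)^TA(I_h\otimes b)$ and
\[
\psi(A)=\sum_i\langle v_i,A'v_i\rangle^2\le\Tr A'^TA'.
\]
If the entries of $A$ lie in $[-1,1]$, then $\psi(A)\le(9h/5)^2$. Equality requires each $2\times2$ block of $A$ to be $\pm\mathbf 1$, and $A'$ to be diagonal in the basis $(v_i)$. So it holds exactly when $A=\pm\sH\otimes\mathbf 1$.

If $A$ is a partial signed permutation, then $\psi(A)\le\sum_{i\le h}|A(\se_i\otimes b)|^2$. Equality requires that $A(I_h\otimes b)=(I_h\otimes b)A'$ and that $A'$ be diagonal in the basis $(v_i)$. The coordinates of $b$ are positive and distinct, so the first condition gives $A=A'\otimes I_2$. Thus equality holds exactly when $A$ is $0$ or $\pm I_{2h}$.

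Cut $W$ and $M_0$ into $2h\times2h$ blocks indexed by $x,y\le rn$. Since $M_0$ has $O(n)$ nonzero entries,
\[
\sum_{i\le h}\|(W+M_0)[p_i]\|_2^2=\frac1{n^2}\sum_{x,y}\psi\big(\sqrt n\,W(x,y)\big)+\frac1n\sum_{x,y}\psi\big(M_0(x,y)\big)+O(n^{-1/2}).
\]
Both sums are maximal for the starred matrices. Second moments are lower semicontinuous under weak convergence, so both sums tend to their maxima. By the equality cases, there are symmetric sign matrices $Z$ and matchings $M$ with
\[
\|W-Z\otimes\sH\otimes\mathbf 1\|_2\to0,\qquad\|M_0-M\otimes I_{2h}\|_2\to0.
\]
Moreover, the second moment of $(W+M_0)[p_1]$ converges to that of its compactly supported limit. This compression is $M\pm\frac95\sqrt h\,Z$ up to $o(1)$ in $\|\cdot\|_2$. Truncating its eigenvalues gives symmetric matrices $\tilde Z$ of bounded norm with $\|Z-\tilde Z\|_2\to0$.

The other projections will read the traces. Up to $o(1)$, the compression of $W+M_0$ to $\R^r\otimes\R^h\otimes b'$ is the direct sum of $h/2$ copies of each of the matrices $Y^\pm=M\pm\frac15\sqrt h\,\tilde Z$. Expand the words of $\mathcal W$ into words
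\[
Y^{\sigma_1}_{a_1c_1}\cdots Y^{\sigma_l}_{a_lc_l},\qquad l\ge2,\quad a_j\ne c_j.
\]
For each of these, choose eigenvectors $w_1,\dots,w_l$ among the $v_i$, not used before, with eigenvalues of signs $\sigma_1,\dots,\sigma_l$. Add to our family the projection onto the span of the orthogonal vectors
\[
(\se_{c_{j-1}}\otimes w_{j-1}+\se_{a_j}\otimes w_j)\otimes b',\qquad j\in\mathbb Z/l.
\]
The resulting compression is supported on a cycle with loops, and its $j$-th edge carries $\frac12Y^{\sigma_j}_{a_jc_j}$. Using other eigenvectors, add a second such projection with $\se_{a_1}$ replaced by $-\se_{a_1}$. This only changes the sign of one edge. A closed walk of length $l$ uses that edge an odd number of times only if it goes around the cycle. So the difference between the $l$-th moments of the two compressions is a nonzero multiple of the trace of the word.

For $h$ large there are enough eigenvectors, and we complete the family with projections of rank one. The traces of the words of $\mathcal W$ have the required limits, and Lemma \ref{lem:words} applies.
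\end{proof}

It remains to separate these compressions in the spectrum, using only a diagonal matrix and matchings. Let $M_1^0,\dots,M_{J'}^0$ be all the $k\times k$ matchings. They span the symmetric matrices with zero diagonal, and their sum is zero. Let $\mathcal F$ be the set of triples $(O,\lambda,\kappa)$, with $O\in\mathrm{SO}(k)$ and $\lambda,\kappa$ real vectors, such that
\[
A:=\sum_i\lambda_iOp_iO^T=\diag(A)+\sum_j\kappa_jM_j^0.
\]
This is a connected real analytic manifold. Given $kn\times kn$ matchings $M_1,\dots,M_{J'}$, put
\[
\mathbb A=\diag(A)\otimes I_n+\sum_j\kappa_jM_j.
\]

\begin{lemma}\label{lem:periodic}
For a dense set of points of $\mathcal F$, the following holds. If $\|\prod_i(\mathbb A-\lambda_i)\|_2\to0$, then, after conjugation by a block diagonal signed permutation, each $M_j-M_j^0\otimes I_n$ has rank $o(n)$.
\end{lemma}

\begin{proof}
The squared norm of a column of $\prod_i(\mathbb A-\lambda_i)$ is an analytic function on $\mathcal F$. It depends only on a labelled ball of fixed radius in the graph of the matchings. So it belongs to a finite list of functions independent of $n$. We use the points of $\mathcal F$ at which no nonzero function of this list vanishes. The hypothesis then implies that all but $o(n)$ columns vanish identically on $\mathcal F$. In any tracial ultraproduct, we therefore have $\prod_i(\mathbb A-\lambda_i)=0$ at every point of $\mathcal F$.

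Taking $\lambda=0$ shows that $\sum\kappa_jM_j=0$ whenever $\sum\kappa_jM_j^0=0$. Hence there is a unital linear map $\Phi$ on the symmetric $k\times k$ matrices with $\Phi(M_j^0)=M_j$ and $\Phi(E_{aa})=E_{aa}\otimes I_n=:P_a$. Taking $\lambda$ to be the indicator of a $p_i$ of rank one shows that $\Phi$ sends every projection of rank one to a projection. Projections that sum to the identity are orthogonal. So $\Phi(B^2)=\Phi(B)^2$ for every symmetric $B$, that is, $\Phi$ is a Jordan homomorphism.

Put $P_{ab}=P_a\Phi(E_{ab}+E_{ba})P_b$ for $a\ne b$. The Jordan identities give
\[
\Phi(E_{ab}+E_{ba})=P_{ab}+P_{ba},\qquad P_{ab}P_{ba}=P_a,\qquad P_{ab}P_{bc}=P_{ac}
\]
for distinct $a,b,c$. Moreover $P_{ab}=P_aM_jP_b$ whenever $(M_j^0)_{ab}=1$. Thus the $P_{ab}$ are matrix units represented by signed permutations between the blocks. Relabelling block $a$ by means of $P_{a1}$ gives $M_j=M_j^0\otimes I_n$ outside $o(n)$ columns.
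\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Suppose that the proposition is false, and fix $\mathcal L$. Choose a point of $\mathcal F$ as in Lemma \ref{lem:periodic}, with $O$ close to the identity, the $\lambda_i$ distinct, and the $\kappa_j$ distinct and positive. Positivity can be arranged because $\sum_jM_j^0=0$. For $L$ large, take $D_0=L\diag(A)$ and the coefficients $1,L\kappa_1,\dots,L\kappa_{J'}$. Let $\mu_0$ be the limiting spectral measure of $LA\otimes I_n+W^*+M_0^*$.

Property (i) holds for these data, so (ii) fails for every $\eps_0$. We can therefore let $L$ and $n=3\cdot2^m$ tend to infinity, and find $W,M_0,\dots,M_{J'}$ such that the spectral measure of $L\mathbb A+W+M_0$ is within $1/L$ of $\mu_0$.

The matrices $V=W+M_0$ are bounded in $\|\cdot\|_2$. Dividing by $L$, we see that the spectrum of the bounded matrices $\mathbb A$ concentrates on the $\lambda_i$. By Lemma \ref{lem:periodic}, we may replace $\mathbb A$ by $A\otimes I_n$. Setting to zero the eigenvalues of $V$ larger than $L^{1/4}$ in modulus is a change of rank $o(n)$. Lemma \ref{lem:pert} then shows that the spectrum near $L\lambda_i$ is asymptotically that of $L\lambda_i+V[Op_iO^T]$. The same holds for the starred matrices. So these compressions have the same limits as the starred ones.

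Now let $O$ tend to the identity along a diagonal sequence. Since $V$ is bounded in $\|\cdot\|_2$, the hypothesis of Lemma \ref{lem:windows} is met. Thus $\mathcal L$ can be satisfied along a sequence of dimensions $3\cdot2^m$. A last diagonal extraction, over increasing lists $\mathcal L$, gives an approximate Walsh system in such dimensions. This contradicts Proposition \ref{prop:rigid}.
\end{proof}

\section{Large deviation lower bound}\label{sec:down}

We return to the matrix $D+W$ of Section \ref{sec:results}, and write
\[
W=\begin{pmatrix}W_0&B^T\\B&W_1\end{pmatrix}.
\]
Here $W_0$ has size $kn$, and $B$ consists of blocks $B_1,\dots,B_J$ of size $Kn\times kn$. Put $C_j=B_j/\sqrt K$. In this section and the next, the constants in $O(\cdot)$ do not depend on $K$ or $n$.

\begin{proof}[Proof of Proposition \ref{prop:down}]
Take for $W_0$ and the $M_j$ the matrices of Proposition \ref{prop:det}(i). Give all the entries of $\sqrt n\,W_1$ the same value, an atom of $\nu$ of mass $\nu_*$. Let $B_j$ be any sign matrix with $B_jM_j=-B_j$. Half of its columns are free, so there are $2^{kKn^2/2}$ choices.

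For a proportion $1-o(1)$ of these choices, both signs occur with frequency $1/2+o(1)$, and
\[
\|C_j^TC_j-(1-M_j)\|=O(K^{-1/2}),
\]
by the convergence of the extreme singular values of a matrix with independent entries \cite{BY}. The matrices $W$ obtained in this way have total probability at least $\exp((\alpha_K-O(1))n^2)$.

Remove the block $W_1$, which has rank at most one. The spectral measures of the resulting matrices lie in a compact set. Let $\mu_K$ be a point in the support of a subsequential limit of their distribution. The required bound holds for every neighborhood of $\mu_K$.
\end{proof}

We record two properties of $\mu_K$. Counting entries gives
\begin{equation}\label{eq:second}
\int x^2\,\mu_K(\dd x)=\tau(D^2)+k^2+2JKk.
\end{equation}
Moreover, by Lemma \ref{lem:pert} for a perturbation of norm $O(\sqrt K)$, the measure $\mu_K$ is obtained from
\begin{equation}\label{eq:clusters}
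\mu_0+\sum_j\Big((K-\tfrac k2)\,\delta_{\Delta_j}+\tfrac k2\,\delta_{\Delta_j+2\kappa_j}\Big)
\end{equation}
by moving mass a distance $O(K^{-1/2})$.

\section{Large deviation upper bound}\label{sec:up}

We show that any nearly optimal way of producing $\mu_K$ must use matchings, as in the previous section.

\begin{proof}[Proof of Proposition \ref{prop:up}]
We choose $K$ large, then $\delta$ small, then $n=3\cdot2^m$ large. Let $W$ satisfy $\dd(\mu_{D+W},\mu_K)\le\delta$. To \emph{truncate} a matrix at a given level means to set its larger singular values to zero.

\smallskip\noindent\emph{Step 1: separation of the clusters.}
For fixed $K$, as $\delta\to0$ and $n\to\infty$, each of $W_0$, $W_1$ and the $B_j$ has only $o(n)$ singular values above some constant depending on $K$. We take this constant larger than $K$. Truncating these blocks at that level gives a bounded matrix $W'$ with $\mu_{D+W'}\to\mu_K$. Also $\tau(DW')\to0$, since $\tau(DW)\to0$ and $W-W'$ has rank $o(n)$ and bounded $\|\cdot\|_2$ norm. By \eqref{eq:second}, we may assume that
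\begin{equation}\label{eq:var}
\|W'\|_2^2\le k^2+2JKk+1.
\end{equation}

Now truncate $W_0$ at $K^{1/8}$, and truncate $W_1$ and the $B_j$ at $K^{5/8}$. We mark the results with tildes. By \eqref{eq:var} and $\|W_0\|_2\le k$, this changes $W$ by a matrix of rank $O(K^{-1/4})n$. Apply Lemma \ref{lem:pert} with the levels $0,\Delta_1,\dots,\Delta_J$. Up to errors $O(K^{-1/8})$, the eigenvalues of $D+\tilde W$ are those of $T_0$ and of the $\Delta_j+T_j$, where
\[
T_0=D_0\otimes I_n+\tilde W_0+\sum_j\kappa_j(1-\tilde C_j^T\tilde C_j),\qquad T_j=N_j+\kappa_j\tilde C_j\tilde C_j^T,
\]
and $N_j$ depends only on $W_1$.

Compare this with \eqref{eq:clusters}. The distribution functions of $\mu_{T_0}$ and $\mu_{T_j}$ agree with those of $\mu_0$ and of $(K-\frac k2)\delta_0+\frac k2\delta_{2\kappa_j}$, up to horizontal errors $O(K^{-1/8})$ and vertical errors $O(K^{-1/4})$.

\smallskip\noindent\emph{Step 2: there are few choices for $W_1$.}
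The largest eigenvalue of $T_0$ is at most $O(K^{1/8})$, so Step 1 gives
\[
\tau(T_0)\le\int x\,\mu_0(\dd x)+O(K^{-1/8})=\Tr D_0+O(K^{-1/8}).
\]
We have $\tau(\tilde W_0)=O(K^{-1/8})$ and $\|\tilde C_j\|_2^2\le\|C_j\|_2^2\le k$. It follows that
\begin{equation}\label{eq:full}
\|\tilde C_j\|_2^2\ge k-O(K^{-1/8})\quad\text{for every }j.
\end{equation}
By \eqref{eq:var}, $\|\tilde W_1\|_2^2=O(K^{7/8})$.

The matrix $W_1-\tilde W_1$ has rank $O(K^{-1/4})n$ and $\|\cdot\|_2$ norm at most $JK$. Such matrices admit a net of mesh one with $\exp(O(K^{3/4}\log K)n^2)$ elements. Given an element of the net, the entries of $W_1$ are determined outside $O(K^{7/8})n^2$ positions, because $\nu$ has finite support. So there are at most $\exp(K^{9/10}n^2)$ possibilities for $W_1$. Each has probability at most $\nu_*^{J^2K^2n^2/2}$.

By \eqref{eq:full}, all but a proportion $O(K^{-1/8})$ of the entries of $\sqrt n\,B_j$ equal $\pm1$. Also $\|C_j-\tilde C_j\|_2=O(K^{-1/16})$ and $\|\tilde C_j\|\le K^{1/8}$. Testing on constant vectors shows that the mean of the entries of $\sqrt n\,B_j$ is $O(K^{-1/16})$. Thus each possible $B_j$ has probability at most
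\begin{equation}\label{eq:prob}
\big(\nu(\{1\})\,\nu(\{-1\})\big)^{kKn^2/2}\exp\big(O(K^{15/16})n^2\big).
\end{equation}
Rounding $B_j$ to a sign matrix changes $C_j$ by $O(K^{-1/16})$ in $\|\cdot\|_2$. Each rounded matrix comes from at most $\exp(K^{9/10}n^2)$ possible matrices $B_j$.

\smallskip\noindent\emph{Step 3: counting the choices for $B_j$.}
Fix $W_1$ and $j$, and write $C=C_j$. Let $\Pi$ project onto the top $kn/2$ eigenvectors of $T_j$. By Step 1, $N_j$ is within norm $O(K^{-1/8})$ of a matrix of rank at most $2kn$. So the spectral projection $P$ of $N_j$ for $[-K^{-1/9},K^{-1/9}]$ has corank at most $2kn$. It depends only on $W_1$, and
\begin{equation}\label{eq:P}
PCC^T=2P\Pi+E_1+E_2,\qquad\|E_1\|=O(K^{-1/9}),\quad\operatorname{rank}E_2=O(K^{-1/4})n.
\end{equation}
Hence, after removing the $O(K^{-1/4})n$ largest singular values of $PC$, the next $kn/2$ are at most $2$ and all the others are $O(K^{-1/18})$. We can therefore write
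\begin{equation}\label{eq:dec}
C=L_0+Y+E,\qquad YV=Y,\quad\|Y\|\le2,\quad\|E\|_2=O(K^{-1/18}).
\end{equation}
Here $V$ is an orthogonal projection of rank $kn/2$, and $L_0$ is the sum of $(1-P)C$ and the removed part of $PC$.

At the price of a change in $Y$ and $E$, we may take $L_0$ and $V$ in nets of mesh $1/K$. The matrices $(1-P)C$ and $V$ have $O(n^2)$ parameters, and the removed part has $O(K^{3/4}n^2)$. So there are at most $\exp(K^{9/10}n^2)$ pairs $(L_0,V)$. From now on $C$ denotes the rounded matrix, whose entries are $\pm(Kn)^{-1/2}$. It still satisfies \eqref{eq:dec}.

Fix $(L_0,V)$. Apply Lemma \ref{lem:count}(a) to $V$ with $\eta=1/\log K$, obtaining a set of columns $I$, a matrix $U$ and a projection $V'$. With $L=L_0-(L_0)_IU$, we get
\begin{equation}\label{eq:lin}
C=C_IU+L+YV'+E',\qquad\|E'\|_2=O(K^{-1/18}\log K),\quad\|YV'\|_2^2\le\frac4{\log K}.
\end{equation}
By Lemma \ref{lem:count}(b) applied to $V'$, each value of $C_I$ is compatible with at most
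\begin{equation}\label{eq:fiber}
2^{(kn/2-|I|)Kn}\exp(K^{59/60}n^2)
\end{equation}
matrices $C$.

Let $\varphi(y)=\min(1,||y|-1|)$. Consider the following two properties of a $Kn\times|I|$ matrix $\Xi$ with entries $\pm(Kn)^{-1/2}$.
\begin{enumerate}
\item[(a)] There is an isometry $O$ with $\|\Xi-O\|_2\le K^{-1/4}$, $PO=O$ and $L^TO=0$.
\item[(b)] The average of $\varphi$ over the entries of $\sqrt{Kn}\,(\Xi U+L)$ is within $1/K$ of its expectation for uniform $\Xi$.
\end{enumerate}
A uniform $\Xi$ has both properties with probability at least $1/2$. For (a), note that $\dE\|\Xi^T\Xi-1\|_2^2=O(1/K)$, and that the projection of $\Xi$ onto any fixed subspace of dimension $O(n)$ has expected squared $\|\cdot\|_2$ norm $O(1/K)$. One then takes a polar decomposition. For (b), use the independence of the rows.

Call $C_I$ \emph{typical} if it differs from a matrix satisfying (a) and (b) in a proportion at most $K^{-1/200}$ of its entries. By concentration on the discrete cube, the proportion of matrices that are not typical is at most
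\begin{equation}\label{eq:atyp}
\exp(-cK^{99/100}n^2),
\end{equation}
with $c>0$ independent of $K$.

\smallskip\noindent\emph{Step 4: a typical block defines a matching.}
In this step, $o(1)$ and $\approx$ refer to $K\to\infty$, uniformly for $n$ large in terms of $K$. Suppose that $C_I$ is typical. Since $\|U\|=O(\log K)$, property (b) and \eqref{eq:lin} show that the expectation in (b) is $o(1)$. By Lemma \ref{lem:fkn}, all but $o(n)$ columns of $U$ are within $o(1)$ of zero or of a signed basis vector.

Let $O$ be the isometry given by (a). By \eqref{eq:lin}, $\|C-OU-L\|_2=o(1)$. The columns of $C$ are unit vectors, and the ranges of $O$ and $L$ are orthogonal. Hence $\|C-\bar C\|_2=o(1)$ for a matrix $\bar C$ with $\bar C_I=O$, each of whose columns either equals some $\pm O\se_i$ or is orthogonal to the range of $O$. Let $s_i\ge1$ be the number of columns equal to $\pm O\se_i$, and let $s=\diag(s_i)$. Then $\tau(s)\le k$, and the transpose of \eqref{eq:P} gives
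\[
Os=\bar C\bar C^TO\approx CC^TO\approx2\Pi O.
\]
Since $\Pi^2=\Pi$, we deduce that $Os^2\approx2\Pi Os\approx4\Pi O\approx2Os$. So $s_i=2$ for all but $o(n)$ indices. As $|I|=(k/2-o(1))n$, these pairs account for all but $o(n)$ columns. Therefore $C^TC\approx1-M$ for some matching $M$.

\smallskip\noindent\emph{Step 5: conclusion.}
If all $J$ blocks were typical, we would have
\[
T_0\approx D_0\otimes I_n+W_0+\sum_j\kappa_jM_j
\]
for some matchings $M_j$. By Step 1, this contradicts Proposition \ref{prop:det}(ii) once $K$ is large. So at least one block is not typical.

Sum over $W_0$, whose probabilities add up to at most one, then over $W_1$, the pairs $(L_0,V)$ and the blocks. By Step 2, \eqref{eq:fiber} and \eqref{eq:atyp},
\[
\frac1{n^2}\log\dP\big(\dd(\mu_{D+W},\mu_K)\le\delta\big)\le\alpha_K+O(K^{59/60})-cK^{99/100}.
\]
Since $59/60<99/100$, the proposition follows.
\end{proof}

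\section{Proof of the main theorem and its corollary}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Fix $K$ so large that both bounds hold and $c_1K^{99/100}>c_0$. Let $\ell=k+JK$. For $N=\ell n$, we have $W/\sqrt\ell=W_N$. After a permutation of the coordinates, which preserves the law of $W_N$, the diagonal of $D/\sqrt\ell$ is the beginning of a fixed sequence of period $\ell$. Let $\mu$ be the image of $\mu_K/\ell$ under $x\mapsto x/\sqrt\ell$. Propositions \ref{prop:down} and \ref{prop:up} give \eqref{eq:main}, with a smaller $\delta$.

Suppose that a large deviation principle held with rate function $\mathcal J$, and let $\iota$ be the infimum of $\mathcal J$ on the closed ball of radius $\delta/2$ about $\mu$. The right-hand side of \eqref{eq:main} would be at most $-\iota$, and the left-hand side at least $-\iota$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
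Let $a$ be the right-hand side of \eqref{eq:main}, and let $b<a$ be a real number larger than the left-hand side. The empirical spectral measure $\hat\mu_N'$ of $H_N'$ satisfies
\[
\dd(\hat\mu_N',\hat\mu_N)^3\le\frac1N\Tr(H_N'-H_N)^2
\]
by the Hoffman--Wielandt inequality. Choose $\eta$ with $\eta^{1/3}<\delta/8$ and $-1/\eta<b$. Then the upper exponential rate of $\{\dd(\hat\mu_N',\mu)\le\delta/4\}$ is at least $a$, while the lower exponential rate of $\{\dd(\hat\mu_N',\mu)<\delta/2\}$ is at most $b$. We conclude as above.
\end{proof}

\appendix
\section{Three auxiliary lemmas}

The first lemma is second order perturbation theory.

\begin{lemma}\label{lem:pert}
Let $D=\bigoplus_i\Delta_iI$ have a bounded number of blocks, with $|\Delta_i-\Delta_j|\ge\gamma$ for $i\ne j$. Let $V$ be symmetric with $\|V\|\le\Theta\le\gamma$. Then the ordered eigenvalues of $D+V$ differ by $O(\Theta^3/\gamma^2)$ from those of
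\[
\bigoplus_i\Big(\Delta_i+V_{ii}+\sum_{j\ne i}\frac{V_{ij}V_{ji}}{\Delta_i-\Delta_j}\Big).
\]
\end{lemma}

\begin{proof}
Write $V=V_{\rm d}+V_{\rm o}$ for the block diagonal and off-diagonal parts. Let $S$ be the antisymmetric matrix with off-diagonal blocks $V_{ij}/(\Delta_i-\Delta_j)$. Then $[S,D]=-V_{\rm o}$, and
\[
e^S(D+V)e^{-S}=D+V_{\rm d}+[S,V_{\rm d}]+\tfrac12[S,V_{\rm o}]+O(\Theta^3/\gamma^2).
\]
The diagonal blocks are the stated ones, and the off-diagonal blocks are $O(\Theta^2/\gamma)$. A second conjugation of the same kind, with a generator of norm $O(\Theta^2/\gamma^2)$, removes the latter up to $O(\Theta^3/\gamma^2)$. Weyl's inequality concludes the proof.
\end{proof}

The second lemma is a robust form of the fact that a subspace of dimension $\rho$ contains at most $2^\rho$ vertices of the cube. The subscript $I$ denotes restriction to the columns in $I$.

\begin{lemma}\label{lem:count}
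Fix $k$. Let $V$ be an orthogonal projection of rank $\rho$ in $\R^{kn}$, let $\eta,\eps\in(0,1/4)$, and let $n$ be large.
\begin{enumerate}
\item[(a)] There are a set $I$, a matrix $U$ with $\|U\|\le4k/\eta$, and an orthogonal projection $V'$ of rank $\rho-|I|\le\eta n$, such that $Y=Y_IU+YV'$ whenever $YV=Y$.
\item[(b)] For any $Kn\times kn$ matrix $L$, the number of matrices $C$ with entries $\pm(Kn)^{-1/2}$ and $\|(C-L)(1-V)\|_2\le\eps$ is at most $2^{\rho Kn}\exp(O(\eps^{1/3})Kn^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\rho\le\eta n$, take $I=\emptyset$. Otherwise we use the restricted invertibility theorem of Spielman and Srivastava \cite{SS}. For $0<\theta<1$, it provides a set $I$ of size $\lfloor\theta^2\rho\rfloor$ such that the principal submatrix $V_{II}$ satisfies $V_{II}\ge(1-\theta)^2\rho/(kn)$. Take $1-\theta=\eta n/(4\rho)$, $U=V_{II}^{-1}V_I^T$ and $V'=V-V_IU$. Then $\|U\|^2=\|V_{II}^{-1}\|\le16k^2/\eta^2$, and the other assertions follow directly.

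(b) Apply (a) with $\eta=\sqrt\eps/2$. Then $C_I$ and $CV'$ determine $C$ up to $O(\eta)$ in $\|\cdot\|_2$. There are at most $2^{\rho Kn}$ choices for $C_I$. The matrix $CV'$ lies in a bounded subset of a space of dimension at most $\eta Kn^2$, which has a net of mesh $\eta$ with $\exp(O(\eta\log\frac1\eta)Kn^2)$ elements. Given $C_I$ and an element of the net, $C$ is determined outside a proportion $O(\eta^2)$ of its entries. The bound follows.
\end{proof}

The last lemma is a qualitative version of the theorem of \cite{FKN}.

\begin{lemma}\label{lem:fkn}
Let $\xi$ be a vector of independent uniform signs, and let $f=\langle\xi,u\rangle+l$, where $u$, $l$ and the dimension vary along a sequence. If $|f|\to1$ in probability, then the distance from $u$ to $\{0,\pm\se_1,\pm\se_2,\dots\}$ tends to zero.
\end{lemma}

\begin{proof}
The polynomial $f^2-1$ has degree two, so its $L^4$ norm is at most three times its $L^2$ norm, by hypercontractivity. It tends to zero in probability, hence in $L^2$ by the Paley--Zygmund inequality. Now
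\[
\dE(f^2-1)^2=(|u|^2+l^2-1)^2+4l^2|u|^2+2\Big(|u|^4-\sum_iu_i^4\Big).
\]
The first two terms force $|u|$ to approach $\{0,1\}$. When $|u|$ is close to $1$, the last term forces one coordinate to carry almost all of the norm.
\end{proof}

\end{document}
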